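\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}

\begin{document}

\title{Two Generators for Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20F05, 11F06; Secondary 22E40}

\begin{abstract}
We show that {\bf two} elements suffice to generate a subgroup of finite index in any non-uniform irreducible lattice of higher real rank, and in any isotropic $S$-arithmetic group of higher rank over a number field.
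\end{abstract}

\maketitle

\section{Introduction}

This paper determines how few elements can generate a subgroup of finite index in a non-uniform arithmetic group of higher rank. Sharma and Venkataramana \cite{SV} proved that three are enough, and expected this to be sharp. We show that the correct number is two.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-uniform irreducible lattice in a connected linear semi-simple Lie group without compact factors and of real rank at least two. There exist $g,h\in\Gamma$ such that $\langle g,h^m\rangle$ has finite index in $\Gamma$ for every $m\geq1$.
\end{theorem}

\begin{theorem}\label{mainS}
Let $G$ be an absolutely almost simple group, isotropic over a number field $K$. Let $S$ be a finite set of places containing the archimedean ones, with $\sum_{v\in S}K_v\text{-rank}(G)\geq2$. Then the conclusion of Theorem \ref{main} holds for every $S$-arithmetic subgroup $\Gamma$ of $G(K)$.
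\end{theorem}

Both theorems apply to every subgroup of finite index in $\Gamma$, so the two-generated subgroups can be taken arbitrarily small. Lubotzky \cite{Lu} asked whether this is so for $SL(n,\Z)$, $n\geq3$. Long and Reid \cite{LR} found a sequence of two-generated subgroups of finite index in $SL(3,\Z)$ with trivial intersection, and Meiri \cite{Me} answered the question for $SL(n,\Z)$. Sarma \cite{Sa} obtained three generators for $S$-arithmetic subgroups of $SL(2)$. Brody, Fisher, Mj and van Limbeek \cite{BFML} record the question as open for all higher rank lattices not commensurable with $SL(n,\Z)$, and obtain some $S$-arithmetic cases under the Greenberg--Shalom hypothesis. Uniform lattices are not treated here.

The proof starts from the following remark. Let $P=MU$ be a parabolic subgroup conjugate to its opposite, and let $h\in P\cap gPg^{-1}$. Then both $h$ and $g^{-1}hg$ lie in $P$. If their images in $P/U$ commute, their commutator lies in $U$. Thus the unipotent generator of \cite{SV} need not be supplied separately. The unipotent group obtained in this way is usually smaller than $U$, and most of the paper is spent enlarging it, case by case along the classification of Tits \cite{T2}. Several tools are adapted from \cite{SV} and \cite{Me}, as indicated where they occur. The main theorems of those papers are not used.

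We close the introduction with our conventions. By the arithmeticity theorem \cite{Ma}, Theorem \ref{main} is the case of Theorem \ref{mainS} in which $S$ has no finite place. Until Section \ref{Sar}, therefore, $\Gamma$ is commensurate to $G(O_K)$. We may replace $G$ by an isogenous group, and $\Gamma$ by a conjugate under $G(K)$. All groups are viewed over $\Q$ by restriction of scalars. ``Zariski dense'' refers to this structure, and Lie algebras are $\Q$-vector spaces.

For a $\Q$-subgroup $L$, we write $\Delta\geq L(\Z)$ if $\Delta$ contains an arithmetic subgroup of $L(\Q)$. For unipotent $L$ this means that $\Delta\cap L$ is Zariski dense in $L$ (\cite{R1}, Chapter II), and then $\Delta$ contains a congruence subgroup of $L$.

Every condition that we impose on $h$ is inherited by its powers, so we only discuss $m=1$. A root of unity which is an eigenvalue, or a quotient of eigenvalues, of a rational matrix of given size has bounded order. Excluding such roots of unity is therefore a Zariski open condition.

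We rely on the following theorem of Tits, Vaserstein, Raghunathan and Venkataramana (\cite{T1}, \cite{Va}, \cite{R2}, \cite{V2}; in this form it is Theorem 1 of \cite{V3}).

\begin{theorem}\label{RV}
Let $L$ be a $\Q$-simple semi-simple group of real rank at least two, and $V^{\pm}$ the unipotent radicals of opposite proper parabolic $\Q$-subgroups. If $\Delta\geq V^+(\Z)$ and $\Delta\geq V^-(\Z)$, then $\Delta\geq L(\Z)$.
\end{theorem}

In particular, it is enough that $\Delta\geq V^+(\Z)$ and that some element of $\Delta\cap L$ conjugates $V^+$ to an opposite radical. For absolutely almost simple groups of $K$-rank one and $S$-rank at least two, the theorem also holds with $S$-arithmetic groups in place of arithmetic ones (\cite{V2}; \cite{Va} for $SL(2)$).

\section{Preliminary results on units and SL(2)}

\subsection{Units}
For units of $O_K$, the first lemma is in \cite{SV}, Section 2. We count imaginary quadratic fields as CM fields.

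\begin{lemma}\label{units}
Suppose that $O_S^*$ is infinite. There are a subfield $F\subset K$ and $\theta\in O_S^*$ such that $\Q(\theta^m)=F$ for all $m\geq1$, and $|\theta|_v>1$ for all finite $v\in S$. The ring $\Z[\theta^{\pm m}]$ has finite index in $R=F\cap O_S$, and $O_S$ is a finite $R$-module. Either $F=K$, or $K$ is a CM field with maximal real subfield $F$.
\end{lemma}

\begin{proof}
Let $F$ be the smallest subfield containing a subgroup of finite index in $O_S^*$. Comparing ranks by Dirichlet's theorem, each place of $F$ below $S$ has only one extension to $K$. This gives the finiteness of $O_S$ over $R$ and the last assertion. The $S$-units of the proper subfields of $F$ span finitely many proper subspaces of the logarithmic space. Choose $\theta\in F$ outside them, in the open cone defined by the inequalities. The normalisation of $\Z[\theta^{\pm m}]$ is then $R$.
\end{proof}

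Call a quadratic \'etale algebra $E/K$ {\bf good} in either of two situations: $K=\Q$ and $E$ is a real quadratic field; or $K$ is totally imaginary and, for some prime $p$ totally split in $K$, exactly one place of $K$ above $p$ splits in $E$.

\begin{lemma}\label{good}
If $E/K$ is good, then $E$ is a field with units of infinite order and of norm one over $K$. Every such unit $\theta$ generates $E$ over $\Q$.
\end{lemma}

\begin{proof}
Existence follows from Dirichlet's theorem. The involution of $E/K$ inverts $\theta$, so it acts non-trivially on $E'=\Q(\theta)$, with fixed field $K'=K\cap E'$. Thus $E=K\otimes_{K'}E'$. If $K\neq\Q$, the number of places above $p$ which split in $E$ is a multiple of $[K:K']$. Hence $K'=K$.
\end{proof}

\subsection{The group SL(2) over a quadratic extension}
Write $e_{12}(x)$ and $e_{21}(x)$ for the elementary matrices. The element $\gamma$ in the next proof is the one used for CM fields in \cite{SV}, Section 2.2.

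\begin{proposition}\label{quadratic}
Let $F$ and $R$ be as in Lemma \ref{units}, let $\fa\neq0$ be an ideal of $R$, and let $E=F(t)$ be a quadratic extension. Put $\Lambda=\langle e_{12}(\fa),e_{21}(t\fa)\rangle$. Then the elements $x$ with $e_{12}(x)\in\Lambda$ span $E$ over $\Q$.
\end{proposition}

\begin{proof}
Write $t^2=\tau t-\nu$ with $\tau,\nu\in F$, and fix $0\neq\alpha\in\fa$. If $\tau=0$, put $\gamma=e_{21}(t\alpha)$. Otherwise choose a unit $\epsilon\neq1$ of $R$ with $\beta=(\epsilon-1)/(\tau\alpha)\in\fa$, and put
\[\gamma=e_{21}(-t\alpha/\epsilon)\,e_{12}(\beta)\,e_{21}(t\alpha).\]
The first column $(a,c)$ of $\gamma$ is $(1,t\alpha)$ in the first case and $(1+\alpha\beta t,\ \nu\alpha^2\beta/\epsilon)$ in the second. In both, $c^2\in F^*$ and $\xi=a/c\notin F$.

We have $\gamma e_{12}(x)\gamma^{-1}=e_{12}(\xi)e_{21}(-c^2x)e_{12}(-\xi)$. So, by Theorem \ref{RV} for $SL_2(R)$, the group $\Lambda$ contains $k=e_{12}(\xi)\,D\,e_{12}(-\xi)$, where $D=\diag(\eta,\eta^{-1})$ and $\eta$ is a power of $\theta$. Since $D$ normalises $\Lambda$, the element $DkD^{-1}k^{-1}=e_{12}(-(\eta^2-1)^2\xi)$ lies in $\Lambda$. Its conjugates by powers of $D$ span $F\xi$, and $E=F+F\xi$.
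\end{proof}

\section{Some General Results}

\subsection{Notation}
Let $\lambda:{\bf G}_m\to G$ be the coroot of the highest $K$-root. It defines a grading $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$, in which $\fg_2$ is the highest root space. Let $P=MU$ and $P^-=MU^-$ be the associated parabolic subgroups, so that $U$ has Lie algebra $\fu=\fg_1\oplus\fg_2$. Put $Z=\exp\fg_2$, $Z^-=\exp\fg_{-2}$ and
\[H=\langle Z,Z^-\rangle .\]

We recall the standard facts. The group $Z$ is central in $U$, and $[\fg_1,\fg_1]=\fg_2$ unless $\fg_1=0$. The group $M$ normalises $H$ and acts irreducibly on $\fg_2$. The group $H$ is absolutely almost simple of $K$-rank one. Each non-zero $Y\in\fg_{-2}$ has a unique {\bf inverse} $Y^{-1}\in\fg_2$ such that $(Y^{-1},d\lambda,Y)$ is an $\mathfrak{sl}_2$-triple, and likewise for $\fg_2$.

Since $H\cap P$ has abelian unipotent radical, the tables of \cite{T2} leave three possibilities for $H$ up to isogeny. We label them by an integer $d$.
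\begin{itemize}
\item $d=1$: $H=SL_2$.
\item $d=2$: $H=Spin(J\oplus\langle e,f\rangle)$, where $J$ is an anisotropic quadratic space of dimension at least $3$ and $e,f$ is a hyperbolic pair. Here $\fg_2=e\wedge J$ and $\fg_{-2}=f\wedge J$. The inverse of $f\wedge y$ is a $K$-multiple of $e\wedge y$.
\item $d\geq3$: $H$ is the special unitary group of the hyperbolic plane over $(D,*)$. Here $D$ has degree $d$ over a quadratic \'etale algebra $E/K$, and $*$ is of the second kind. The inner forms correspond to $E=K\times K$.
\end{itemize}

We call the $G(K)$-conjugates of $P$ {\bf cusps}, and write $\infty=P$ and $0=P^-$. For $\Delta\subset G(K)$ and a cusp $p$, let $W(p)$ be the Lie algebra of the Zariski closure of the intersection of $\Delta$ with the unipotent radical of $p$. Put $W=W(\infty)$; it is normalised by $\Delta\cap P$. If $W=\fu$ and some element of $\Delta$ moves $\infty$ to an opposite cusp, then $\Delta\geq G(\Z)$ by Theorem \ref{RV}. So our aim is usually to prove that $W=\fu$.

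An element $\delta$ of the big Bruhat cell is uniquely $\delta=unu'$, where $u,u'\in U$ and $n=n(\delta)$ interchanges $\infty$ and $0$. The possible $n$ form a coset of $M$. Suppose that $\delta\in\Delta$ and $\Delta\geq V(\Z)$, where $V\subset U$ either contains $Z$ or is contained in $Z$. Then $V$ is normal in $U$, and so
\begin{equation}\label{pair}
u^{-1}\Delta u\geq V(\Z)\quad\text{and}\quad u^{-1}\Delta u\geq(nVn^{-1})(\Z).
\end{equation}

\subsection{Unipotent elements and arithmeticity}

\begin{lemma}\label{first}
Suppose that $\Delta$ contains $h$ and $vh_1v^{-1}$, where $h,h_1\in M$ commute and $v=\exp(v_1+v_2)$ with $v_i\in\fg_i$. Assume that neither $h$ nor $h_1$ has the eigenvalue $1$ on $\fg_1$, and that $h$ has no eigenvalue common to $\fg_1$ and $\fg_2$. Then $W=(W\cap\fg_1)\oplus(W\cap\fg_2)$, and $W$ contains $v_1$ and $(h-1)(h_1-1)v_2$.
\end{lemma}

\begin{proof}
The decomposition holds because $W$ is $h$-stable. The space $W\cap\fg_1$ is stable under both $h$ and $h_1$. The commutator of the two given elements lies in $\Delta\cap U$, and its $\fg_1$-component is $(h-1)(1-h_1)v_1$. Hence $v_1\in W$. It follows that $v$ normalises $W$, and therefore so does $h_1$. Modulo $\exp W$ we have $v=\exp v_2$, and the commutator is $\exp((h-1)(1-h_1)v_2)$.
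\end{proof}

We apply this to $\Delta=\langle g,h\rangle$ with $g=nv^{-1}$ and $h_1=n^{-1}hn$. The eigenvalues of $h_1$ on $\fg_i$ are then the inverses of those of $h$.

The next criterion is a variant of those in \cite{SV}, Section 2.4.

\begin{proposition}\label{criterion}
Let $\Delta$ be Zariski dense, and let $L\supset H$ be a $\Q$-simple subgroup of real rank at least two with $\Delta\geq(L\cap U)(\Z)$. Suppose that some $h\in\Delta\cap\Gamma\cap L\cap M$ has no root of unity as an eigenvalue on $\fg_1$. Then $\Delta\geq G(\Z)$.
\end{proposition}

\begin{proof}
Let $\delta=unu'\in\Delta$. By (\ref{pair}), $u^{-1}\Delta u$ contains arithmetic subgroups of $L\cap U$ and of $Z^-$. A non-trivial element of $Z^-$ conjugates $L\cap U$ to an opposite radical of $L$. So $u^{-1}\Delta u\geq L(\Z)$, and $uh^ku^{-1}h^{-k}\in\Delta\cap U$ for some $k\geq1$. Its $\fg_1$-component is $(1-h^k)u_1$, where $u_1$ is that of $u$. Choose finitely many $\delta$ for which the $u_1$ span $\fg_1$, and a common $k$. As $1-h^k$ is invertible on $\fg_1$ and $W\supset\fg_2$, we get $W=\fu$.
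\end{proof}

\subsection{The choice of $g$}
In this subsection $G$ is simply connected. As in \cite{SV}, Section 3.2, we use the fact that a maximal torus lies in only finitely many connected subgroups.

\begin{lemma}\label{dense}
For every prime $p$ there is a non-empty open set $\Omega\subset G(\Z_p)$, contained in the big cell, such that $\langle g,\exp X\rangle$ is Zariski dense for all rational $g\in\Omega$ and all non-zero $X\in\fg_2$.
\end{lemma}

\begin{proof}
Fix a maximal torus $T_0$ over $\overline\Q$. A connected subgroup containing $T_0$ has finitely many closed orbits on $G/P$, since each contains a fixed point of $T_0$. Let $Y$ be the union, over all such subgroups, of the closed orbits other than $G/P$. It is a proper closed subset.

Consider the elements $g=xtx^{-1}$, where $t\in T_0$ has root values distinct from each other and from $1$, and $x^{-1}\infty\notin Y$. They contain a Zariski dense open subset of the big cell. Let $\Omega$ consist of the points of this subset in $G(\Z_p)$ whose connected centraliser is anisotropic over $\Q_p$. It is open, and it is non-empty by \cite{PR}, Theorem 6.21.

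Let $g\in\Omega$ be rational, with connected centraliser $T$. Let $R$ be the identity component of the Zariski closure of $\langle g,\exp X\rangle$. Since $g$ lies in no proper parabolic $\Q$-subgroup, $R$ is reductive \cite{BT}. Over $\overline\Q$, its Lie algebra is a sum of root spaces of $T$ and a subspace of $Lie(T)$. So $R'=RT$ is a reductive group, and it suffices to prove that $R'=G$.

By the Jacobson--Morozov theorem, $X$ lies in an $\mathfrak{sl}_2$-triple of $R$. The corresponding cocharacter $\lambda'$ defines the same parabolic subgroup $P$ as $\lambda$. Hence $R'\cap P$ is parabolic in $R'$, and the orbit $R'\infty$ is closed. By the choice of $g$, this orbit is all of $G/P$. So $Lie(R')$ contains all the negative weight spaces of $\lambda'$ in $\fg$. As $R'$ is reductive, it also contains the positive ones, and $R'=G$.
\end{proof}

\begin{lemma}\label{choice}
Let $\Omega_p\subset G(\Z_p)$ be non-empty open sets, for finitely many sufficiently large primes $p$. Let $\Omega_\infty\subset G(\R)$ be non-empty, open, and stable under right multiplication by $U(\R)$ and $\lambda(\R_{>0})$. Then some $g\in\Gamma$ lies in all these sets and in a set $\Omega$ as in Lemma \ref{dense}.
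\end{lemma}

\begin{proof}
Take $\Omega$ at one more large prime. By strong approximation, a whole coset $\gamma\Gamma'$ of a subgroup of finite index satisfies the $p$-adic conditions. Choose a non-empty open set $\Omega_1$, and neighbourhoods $N^-\subset U^-(\R)$ and $N_0\subset M(\R)$ of $1$, with $\Omega_1N^-N_0\subset\Omega_\infty$ and $\lambda(t)N^-\lambda(t)^{-1}\subset N^-$ for $t\geq1$. Put $\Omega_2=N^-N_0U(\R)$. Then $\Omega_1\lambda(t)\Omega_2\subset\Omega_\infty$ for $t\geq1$. By the mixing theorem of Howe and Moore \cite{HM}, this set meets $\gamma\Gamma'$ when $t$ is large.
\end{proof}

We call an element given by Lemma \ref{choice} {\bf generic}. The lemma lets us prescribe open conditions on $n(g)$ at finitely many places, provided the real condition is invariant under $\lambda$. Such use of local conditions to control tori follows Prasad and Rapinchuk \cite{PrR}.

After conjugating $\Gamma$ by an element of $U(K)$, we write $g=nv^{-1}$. Replacing $g$ by $gu$, with $u$ in a small congruence subgroup of $U$, preserves $n$ and all the local conditions. So, after $n$ and $h$ have been chosen, {\bf we may take $v$ in any given non-empty Zariski open subset of $U$}.

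\section{Groups for which $H$ has higher rank}\label{higher}

Suppose that $H$ has real rank at least two. We take a generic $g=nv^{-1}$, and an element $h\in\Gamma\cap H\cap M$ which commutes with $n^{-1}hn$ and has no root of unity as an eigenvalue on $\fg_1$. Put $\Delta=\langle g,h\rangle$. By Lemma \ref{dense} and Proposition \ref{criterion} with $L=H$, it is enough to prove that $W\supset\fg_2$.

Once $W$ contains some $0\neq X\in\fg_2$, the group $\Delta$ is Zariski dense. The elements
\[Y=\Ad(n(\delta))X\qquad(\delta\in\Delta\text{ in the big cell})\]
are then Zariski dense in an $M$-orbit. As $\fg_2$ is irreducible, it suffices to prove that $Y^{-1}\in W$ for all these $Y$ outside a proper closed subset of the orbit.

We shall use that a non-zero algebraic number which is not a root of unity is not conjugate to its square, as their heights differ.

\medskip
{\it Case 1. $K$ has infinitely many units and $d[K:F]\leq2$}, with $F$ as in Lemma \ref{units}.

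Take $h=\lambda(\theta)$, after replacing $\theta$ by a power. Then $n^{-1}hn=h^{-1}$. Choose $X=v_2\neq0$. By Lemmas \ref{first} and \ref{units}, $\Delta\supset\exp(\fa X)$ for some ideal $\fa\neq0$ of $R$. For $\delta=un'u'\in\Delta$, the group $u^{-1}\Delta u$ contains $\exp(\fa X)$ and $\exp(\fa Y)$.

If $Y^{-1}\in FX$, there is nothing to prove. Otherwise $X$ and $Y$ lie in the Lie algebra of a subgroup of $H$ isogenous to $R_{E/F}SL_2$, with $[E:F]=2$. For $d=1$ this is $H$ itself. For $d=2$, where $X=e\wedge x$ and $Y=f\wedge y$, it is $Spin\langle e,f,x,y\rangle$. In suitable coordinates $\exp X=e_{12}(1)$ and $\exp Y=e_{21}(t)$, with $t\notin F$. Since $u$ centralises $Z$, Proposition \ref{quadratic} gives $Y^{-1}\in W$.

\medskip
{\it Case 2. $d=2$, and $K$ is $\Q$ or a CM field.}

The form $J$ is not definite at any real place. By the Hasse--Minkowski theorem, it has dimension $3$ or $4$. The element $n$ acts on $H$ through a proper similitude of $J\oplus\langle e,f\rangle$ interchanging the lines of $e$ and $f$. Let $\phi$ be its restriction to $J$, with multiplier $\nu$.

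For $n$ in a dense open set we obtain a $\phi$-stable $K$-plane $\Pi\subset J$. In dimension $3$ it is the orthogonal complement of the axis of $\phi$. In dimension $4$, $\phi$ is improper, and we take $\Pi=\ker(\phi^2-\nu)$. Over $\R$, every non-degenerate plane arises in this way from an element of $H$. So does every unimodular plane, from an integral element, at large primes. We can therefore choose $g$ so that the discriminant algebra $E$ of $\Pi$ is good.

The torus $Spin(\Pi)\subset H\cap M$ is the norm one torus of $E/K$, and $n$ normalises it. Let $h\in\Gamma$ be an element of it of infinite order, given by a unit $\theta$. Then $h$ acts on $\Pi\simeq E$ by $\theta^2$, and trivially on $\Pi^\perp$. The weights of $\lambda$ on the $H$-module $\fg_1\oplus\fg_{-1}$ are $\pm1$, so this module is a sum of spin representations. Hence the eigenvalues of $h$ on $\fg_1$ are conjugates of $\theta$. Choose $v_2\notin e\wedge\Pi^\perp$. By Lemmas \ref{first} and \ref{good}, $W\supset e\wedge\Pi$.

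Fix $0\neq X\in e\wedge\Pi$, and consider $Y=f\wedge y$ as above, with $y$ not orthogonal to $\Pi$. By (\ref{pair}), a conjugate of $\Delta$ under $U(K)$ contains a lattice in $\exp(e\wedge\Pi)$ and an element $\exp(NY)$, $N\neq0$. The element $n(\exp NY)$ acts on $J$ by the reflection $r$ in $y$. By (\ref{pair}) again, another such conjugate $\Delta'$ contains lattices in $\exp(e\wedge\Pi)$ and in $\exp(f\wedge r\Pi)$.

Now $\Pi\cap r\Pi\supset\Pi\cap y^\perp\neq0$. The group $L=Spin(r\Pi\oplus\langle e,f\rangle)=R_{E/K}SL_2$ has higher rank. So Theorem \ref{RV} gives $\Delta'\geq L(\Z)$, whence $W\supset e\wedge r\Pi$. As $y\in\Pi+r\Pi$, we get $Y^{-1}\in W$.

\medskip
{\it Case 3. $d\geq3$.}

The element $n$ acts on $H$ through an anti-diagonal similitude, with lower entry $c\in D^*$ say. Thus
\[n^{-1}\diag(a,a^{*-1})\,n=\diag(\iota(a)^{-1},\iota(a)^*),\qquad \iota(a)=c^{-1}a^*c.\]
Put $s=c^{-1}c^*$, so that $\iota(s)=s^{-1}$. For $n$ in a dense open set, $B=E[s]$ is a maximal \'etale subalgebra of $D$. It is $\iota$-stable, and $B=B_0\otimes_KE$, where $B_0$ is the fixed algebra of $\iota$.

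The torus
\[T=\{\diag(a,a^{*-1}):a\in B,\ N_{B/E}(a)=1\}\]
is normalised by $n$. It is isogenous to $T^+\times T^-$, where $T^+$ is the norm one torus of $B_0/K$ and $T^-$ is its twist by $E$. We choose $g$ so that $T(\Z)$ is Zariski dense in $T$.

Let $\tilde E$ be the normal closure of $E$ over $\Q$. At a place above a large prime totally split in $\tilde E$, the group $H$ is $SL_{2d}$. If $n$ has anti-diagonal blocks $b_1,b_2$, the completion of $B_0$ is generated by $b_1b_2$. So its unramified splitting type can be prescribed independently at all these places. Using finitely many primes, we arrange that the Galois group of $B_0$ over $\tilde E$ meets every conjugacy class of $S_d^{[K:\Q]}$. By Jordan's lemma it is then the whole group. The rational character module of $T^\pm$ is the sum of the standard representations of the factors, and these are permuted transitively by the Galois group of $\Q$. So $T^+$ and $T^-$ are $\Q$-simple and anisotropic.

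The group $T^+(\R)$ is non-compact since $d\geq3$. So is $T^-(\R)$, if some archimedean place of $K$ splits in $E$. If none does, we require at one real place that $s$ have an eigenvalue of absolute value different from $1$. This is a non-empty open condition in $SU(d,d)$. It gives $B_0$ a complex place, and again $T^-(\R)$ is non-compact. Thus $T^\pm(\Z)$ is infinite, hence Zariski dense in $T^\pm$.

Over $\C$, for each embedding of $K$, the torus $T$ is the diagonal torus $\{(x_i),(y_j)\}$ of $SL_d\times SL_d$. Its weights on $\fg_2$ are the $x_i/y_j$, each occurring once. The $H$-module $\fg_1\oplus\fg_{-1}$ has $\lambda$-weights $\pm1$, so it is a sum of standard representations and their duals. The weights of $T$ on $\fg_1$ are therefore among the $x_i$ and $y_j^{-1}$. All these characters are non-trivial and distinct.

Choose $h\in T\cap\Gamma$ on which neither they nor their quotients take roots of unity as values. Choose $v_2$ to be a cyclic vector for $h$ on $\fg_2$. Lemma \ref{first} gives $W\supset\fg_2$.

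\medskip
These three cases cover all $G$ for which $H$ has higher rank.

\section{Groups for which $H$ has rank one}

Now let $H$ have real rank one. Then $K$ is $\Q$ or imaginary quadratic, $\fg_1\neq0$, and $\fg_2\otimes\R$ is the highest restricted root space of the simple group $G(\R)$. Either $d=1$, or $K=\Q$ and $J$ is definite. In the latter case the highest root has multiplicity at least $3$. By the tables of real forms, $G(\R)$ is then locally $Sp(p,q)$ with $p,q\geq2$, or $SL_n(\bH)$ with $n\geq3$, or $E_{6(-26)}$.

The groups with real root system $A_2$ are left to Section \ref{A2}. The others are as follows.

\begin{itemize}
\item[(a)] $d=1$, and $G$ is of type $A_n$ ($n\geq4$), of type $C_n$ ($n\geq2$), or exceptional (including $^3D_4$ and $^6D_4$).

\item[(b)] $d=1$, and $G$ is of type $B_n$ or $D_n$ ($n\geq3$, with $D_3=A_3$, and no triality). Then $G$ is isogenous to the special unitary group of a skew-hermitian module $eD\oplus\cX\oplus fD$. Here $D$ is a quaternion algebra over $K$, possibly split, $e,f$ is a hyperbolic pair, and $P$ is the stabiliser of $eD$. In case (b) we suppose that $D$ is {\bf not} a definite algebra over $\Q$.

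\item[(c)] $K=\Q$, and $G$ is isogenous to the special unitary group of a hermitian or skew-hermitian module $eD\oplus\cX\oplus fD$, with $\cX$ free of rank $l\geq2$. The group $SU(\cX)$ is $\Q$-simple, with real points $SO^*(2l)$, $Sp(p-1,q-1)$ or $SL_l(\bH)$. In the first two cases $D$ is a definite quaternion algebra. In the third it has degree two over a quadratic \'etale algebra, with an involution of the second kind.
\end{itemize}

We check that a skew-hermitian form over a definite $D$ falls under (b) or (c). The value $l=1$ would give real rank one. For $l\geq2$, the group $SU(\cX)$ is $\Q$-simple unless $G$ is of inner type $D_4$. In that case the connected centraliser of $H$ is isogenous to a product of three groups $SL_1(D_i)$, one of which is non-compact. By triality we may take $D$ to be the corresponding algebra, and we are in case (b).

\subsection{The groups in (a)}
The following is the two generator analogue of the multiplicity one criterion of \cite{SV}.

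\begin{proposition}\label{multone}
Suppose that $h\in\Gamma\cap M$ centralises $H$. Suppose that no eigenvalue of $h$ on $\fg_1\otimes_\Q\C$, and no quotient of two of them (listed with multiplicity), is a root of unity. Then $\langle g,h\rangle$ has finite index in $\Gamma$ for some $g\in\Gamma$.
\end{proposition}

\begin{proof}
Take $\gamma\in H\cap\Gamma$ outside $P$, and $v\in U\cap\Gamma$ with $v_1$ cyclic for $h$. Put $g=\gamma v^{-1}$. Then $g^{-1}hg=vhv^{-1}$, so $W\supset\fg_1$ by Lemma \ref{first}. Thus $W=\fu$, and $g\infty$ is opposite to $\infty$.
\end{proof}

In case (a), let $C$ be the derived group of the connected centraliser of $H$. It is $K$-simple and $C(\R)$ is non-compact, so $C(\Z)$ is Zariski dense in $C$. The weights of a maximal torus of $C$ on $\fg_1$ are non-trivial and distinct. Indeed, outside type $A$ they are the $\beta-\alpha/2$, where $\alpha$ is the highest absolute root and $\beta$ runs over the roots in $\fg_1$. In type $A_n$ they are the weights of the standard representation of $SL_{n-1}$ and of its dual, with $n-1\geq3$. So Proposition \ref{multone} applies.

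\subsection{The groups in (b)}
Write vectors as $(a,\eta,c)=ea+\eta+fc$, with the form $\bar ac'-\bar ca'+\langle\eta,\eta'\rangle$. For $\xi\in\cX$ and $w\in D$ with $w-\bar w=\langle\xi,\xi\rangle$, the elements of $U$ and $U^-$ are
\begin{align*}
u(\xi,w)&:(a,\eta,c)\mapsto(a+\langle\xi,\eta\rangle+wc,\ \eta+\xi c,\ c),\\
u^-(\xi,w)&:(a,\eta,c)\mapsto(a,\ \eta+\xi a,\ c-\langle\xi,\eta\rangle-wa).
\end{align*}
Thus $\fg_1=\cX$ and $\fg_2=K$, and the bracket is $\Trd\langle\xi,\eta\rangle$. If $w$ is invertible, then
\begin{equation}\label{bruhat}
u^-(\xi,w)\in u(-\xi w^{-1},-w^{-1})\,\mu\,U,
\end{equation}
where $\mu e=-fw$, $\mu f=e\bar w^{-1}$ and $\mu\eta=\eta-\xi w^{-1}\langle\xi,\eta\rangle$ for $\eta\in\cX$. Moreover $\mu\,u(\eta,*)\,\mu^{-1}=u^-(\mu(\eta)\bar w,*)$.

\medskip
{\it Step 1: the generators.} Take a generic $g=nv^{-1}$, and write $ne=fc$. Multiplying $n$ by local points of $SL_1(D)$ shows that we can make $E=K[c]$ good. Let $h=\diag(\theta,1,\theta)\in\Gamma$, where $\theta\in E$ is a unit of norm one and infinite order. Then $h$ commutes with $n$. It acts on $\cX=\fg_1$ by right multiplication by $\bar\theta$, and trivially on $\fg_2$.

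Choose $x=v_1$ so that $q=\langle x,x\rangle$ is invertible, $q\notin E$ and $\Trd(qE)\neq0$. By Lemmas \ref{first} and \ref{good}, $W\supset xE$. Taking brackets, $W\supset\fg_2$. So $\Delta=\langle g,h\rangle$ is Zariski dense, and $\Delta\geq V(\Z)$ for $V=\{u(\xi,w):\xi\in xE\}$.

We shall show that $W\supset xD$. This suffices, by Proposition \ref{criterion} applied to $L=SU(eD\oplus xD\oplus fD)$. This group is absolutely almost simple, and it has higher rank because it contains $H\cdot SL_1(D)$. Conjugating $\Delta$ by $U(K)$ does not change $W$, and we do so freely in Steps 2 and 3.

\medskip
{\it Step 2: a second unipotent group.} Apply (\ref{pair}) to a non-trivial element $u^-(0,t)$ of $\Delta$. We may then assume that $\Delta$ contains a lattice in $\{u^-(\xi,w):\xi\in xE\}$. After scaling $x$ by an integer, $\Delta$ contains $u^-(x,w)$ with $w=t+q/2$, for infinitely many integers $t$. Choose $t$ so that $w$ is invertible and $\zeta=w^{-1}\bar w^2$ is not in $K$.

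Apply (\ref{pair}) and (\ref{bruhat}) to this element. We may now assume that $\Delta\geq V(\Z)$ and $\Delta\geq V'(\Z)$, where
\[V'=\{u^-(\xi,*):\xi\in x\zeta E'\},\qquad E'=\bar w^{-1}E\bar w .\]
Since $\zeta\in K[q]\setminus K$, our conditions on $q$ show that $\zeta$ neither lies in $E$ nor is orthogonal to $E$ for the trace form. The same holds for $E'$, because $\zeta$ commutes with $\bar w$.

\medskip
{\it Step 3: new elements of $P$.} Define $\kappa\in K^*$ by $\kappa(\zeta-\bar\zeta)=\Nrd(\zeta)q$. For $0\neq\epsilon\in E'$ put
\[y_\epsilon=u^-(x\zeta\epsilon,\ \kappa\bar\epsilon\zeta\epsilon)\in V'.\]
By (\ref{bruhat}), $y_\epsilon\in u_\epsilon\mu_\epsilon U$, where $u_\epsilon$ has $\fg_1$-component $-x\epsilon/(\kappa\Nrd\epsilon)$. The action of $\mu_\epsilon$ on $\cX$ is $\eta\mapsto\eta-\kappa^{-1}x\bar\zeta\langle x,\eta\rangle$, which is independent of $\epsilon$.

Fix $0\neq s\in E'$ of trace zero, divisible enough that $y_s\in\Delta$. For a unit $\tau\in E'$ of norm one, put $\epsilon_\pm=s\tau^{\pm1}$, and abbreviate $y_{\epsilon_\pm}$ to $y_\pm$, and so on. As $\epsilon_+-\epsilon_-\in K$, the element $u=u_+u_-^{-1}$ lies in $V$. When $\tau$ tends to $1$ in the congruence topology, $y_\pm$ tends to $y_s$ and $u$ tends to $1$. So $y_+$, $y_-$ and $u$ lie in $\Delta$ for infinitely many $\tau$.

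For these $\tau$, the element $y_+^{-1}uy_-$ lies in $\Delta\cap P$. Its Levi component is
\[\mu_+^{-1}\mu_-=\diag(a,1,\bar a^{-1}),\qquad a=\tau^{-1}(\zeta s)^{-1}\tau^2(\zeta s)\tau^{-1}.\]
Hence $W\cap\fg_1$ is stable under right multiplication by $\bar a$, as well as by $E$. No algebra lies strictly between $E$ and $D$, so it remains to find $\tau$ with $a\notin E$.

Split $D$ so that $\tau=\diag(t,t^{-1})$. By Step 2, all four entries of $\zeta s$ are non-zero. So are those of the projection $\pi=(\zeta s)^{-1}\diag(1,0)(\zeta s)$. We find
\[a_{12}=(t^2-t^{-2})\pi_{12},\qquad a_{11}-a_{22}=-(t^4-t^{-4})\pi_{22}.\]
The ratio of these two numbers varies with $t$, whereas it is constant on $E\setminus K$. Thus $a\notin E$ for some $\tau$, and $W\supset xD$.

\subsection{The groups in (c)}
Put $C=SU(\cX)$. It centralises $H$, it has Zariski dense integral points, and $\fg_1\simeq\cX$ as a $C$-module. The $\Q$-algebra generated by $C$ on $\cX$ is $End_D(\cX)$.

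Choose $\xi\in\cX$ with $q=\langle\xi,\xi\rangle$ invertible. The Gram matrix of $e,\xi,fq$ is $q$ times the anti-diagonal unit matrix. So a split $\Q$-group $H_1=SO(2,1)$ acts on these three vectors by rational matrices, and embeds in $G$. Let $\xi^\pm\in\fg_{\pm1}$ span its root spaces.

Let $r\in C$ be $-1$ on $\xi D$ and $1$ on its orthogonal complement. Then $\Ad(r)\xi^+=-\xi^+$. Every Weyl element of $H_1$ is $\mu=\mu_0r$, where $\mu_0$ acts trivially on $\cX$ and hence commutes with $C$.

We claim that $b$ and $rbr$ generate the algebra $End_D(\cX)$ for all $b$ in a non-empty Zariski open subset of $C$. The condition is open, so it is enough to find a complex solution. Take $b$ generating a dense subgroup of a maximal torus. The conjugates of $r$ generate $C$, so a general conjugate of $r$ normalises none of the finitely many proper connected subgroups containing this torus. After conjugating $b$, the group $\langle b,r\rangle$ is therefore Zariski dense in $C$. So is its subgroup $\langle b,rbr\rangle$, which has index at most two. This proves the claim.

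Take $\gamma=u_1\mu u_2\in H_1\cap\Gamma$ of infinite order and outside $P$. Let $\Lambda\subset u_2\Gamma u_2^{-1}$ be an arithmetic subgroup of $C$ normalised by $r$. Choose a semi-simple $b\in r\Lambda$ as in the claim, such that no eigenvalue on $\cX$, and no quotient of distinct eigenvalues, is a root of unity. Put
\[g=u_1\mu(rb)u_2=\gamma\cdot u_2^{-1}(rb)u_2\in\Gamma.\]
After conjugating $\Gamma$ by $u_1^{-1}$, we have $g=\mu_0bv^{-1}$. Here $v^{-1}=u_2u_1$ lies in $\exp\Q\xi^+$, and it is non-trivial since $\gamma^2\neq1$. As $b^2\in\Lambda$, some power $h$ of $b$ lies in $\Gamma$. It commutes with $\mu_0b$, and $\Q[h^k]=\Q[b]$ on $\cX$ for all $k\geq1$.

By Lemma \ref{first}, $W\cap\fg_1$ contains $\xi^+$ and is $b$-stable. Since $v$ normalises $W$, we have $W(0)=\Ad(\mu_0b)W$. This contains $\Ad(\mu_0)\xi^+=-\Ad(\mu)\xi^+$, which is a multiple of $\xi^-$.

Thus $\Delta=\langle g,h\rangle$ contains a non-trivial $y\in\exp\Q\xi^-$. Write $y=u\mu'u'$ in $H_1$, so that $u,u'\in\exp W$. For $k$ sufficiently divisible, $uh^ku^{-1}h^{-k}$ lies in a prescribed congruence subgroup of $\exp W$, and so $uh^ku^{-1}\in\Delta$. Hence $\Delta\cap P$ contains
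\[y^{-1}uh^ku^{-1}y=u'^{-1}(rh^kr)u'.\]
So $W\cap\fg_1$ is stable under $rbr$ too. It therefore contains $End_D(\cX)\xi=\cX$, and $W=\fu$.

\section{Groups with real root system $A_2$}\label{A2}

It remains to treat the groups with $\fg\otimes\R=\mathfrak{sl}_3(A)$, where $A$ is the algebra of real numbers, complex numbers, quaternions or octonions. The last case is $E_{6(-26)}$. Put $k=\dim A$. For distinct $i,j\in\Z/3$, the real root spaces have coordinates $e_{ij}(x)$, $x\in A$, with
\[[e_{ij}(x),e_{jl}(y)]=e_{il}(xy)\qquad(i,j,l\text{ distinct}).\]

\subsection{Groups of $\Q$-rank two}
Here $h$ is a root element, and we begin as in \cite{Me} (see also \cite{V1}). The root spaces $\fg_{ij}$ are rational. The rational building is a projective plane, with standard triangle $p_0,p_1,p_2$.

Consider the open set of $g$ for which $p_0,gp_0,g^2p_0$ form a triangle. After a conjugation this is the standard triangle. Then $g=nv$, where $n$ permutes the $p_i$ cyclically and $v$ lies in the abelian group $\exp(\fg_{02}+\fg_{12})$. So $\Ad(g)$ maps $\fg_{02}$ to $\fg_{10}$, and $\fg_{12}$ to $\fg_{20}$. We obtain bilinear maps
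\[X*X'=[\Ad(g)X,X']\in\fg_{12},\qquad Y\circ Y'=\Ad(g)^{-1}[Y,\Ad(g)Y']\in\fg_{02},\]
for $X,X'\in\fg_{02}$ and $Y,Y'\in\fg_{12}$. The pairs $(g,X)$, with $X$ in the space $\fg_{02}$ attached to the triangle of $g$, form a vector bundle over our open set.

\begin{lemma}\label{generate}
For $(g,X)$ in a non-empty Zariski open set, $X$ generates $\fg_{02}\oplus\fg_{12}$ under these two operations.
\end{lemma}

\begin{proof}
The condition is open, so one real example suffices. Let $g$ act by $e_{ij}(x)\mapsto e_{i+1,j+1}(a(x))$, with $a\in Aut(A)^0$, and let $X=e_{02}(x)$. The subspaces generated by $X$ are $e_{02}(B)$ and $e_{12}(B')$, where
\[a(B)B\subset B',\qquad B'a(B')\subset a(B).\]
As $A$ is a division algebra, $\dim B=\dim B'$. Moreover $a(B)x'=B'$ and $y\,a(B')=a(B)$ for all non-zero $x'\in B$ and $y\in B'$.

The case $k=1$ is clear. If $k=2$, take $x^3\notin\R$; then $B$ contains $x$ and $x^4$, so $B=A$.

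Let $k\geq4$. The first equality gives $B'\overline B=a(B)$. Comparing with the second, $\overline B=a(B')$. Conjugating the relation $a(B)B=B'$ now gives
\[\overline{B'}=\overline B\,a(\overline B)=a(B'\overline B)=a^2(B).\]
Since also $\overline{B'}=a^{-1}(B)$, the space $B$ is stable under $a^3$. For general $a$, the map $a^3$ has $k-1$ distinct eigenvalues. So $\dim B\geq k-1$ for general $x$. Suppose that $B$ were a hyperplane, with normal vector $\nu$. Then $a(\nu)x'$ would be normal to $B'$ for every $x'\in B$, which forces $\dim B=1$. Hence $B=B'=A$.
\end{proof}

Choose $g\in\Gamma$ and a rational $X$ as in the lemma, with $h=\exp X\in\Gamma$. We may also require that $g^3p_0$ is not on the line $p_0p_1$. Both operations are realised by commutators in $\Delta=\langle g,h\rangle$. So $\Delta$ contains lattices in $\exp\fg_{02}$, $\exp\fg_{12}$ and $\exp\fg_{10}$. These groups make up the unipotent radical of the stabiliser of the flag $(p_1,p_0p_1)$, and $g^2$ moves this flag to an opposite one. By Theorem \ref{RV}, $\Delta$ has finite index.

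\subsection{Groups of $\Q$-rank one}
Now $\fg_1\otimes\R=\fg_\alpha\oplus\fg_\beta$, the sum of the two simple real root spaces. The centre of $M$ has $\Q$-rank one and real rank two. So its anisotropic part contains an element $h\in\Gamma$ of infinite order. This element centralises $H$. It acts on $\fg_\alpha$ and $\fg_\beta$ by scalars $\theta^{\pm1}\in K\otimes\R$, with $|\theta|\neq1$.

If $k=1$, or if no power of $\theta$ is real, Proposition \ref{multone} applies. So assume that $k\geq2$ and, replacing $h$ by a power, that $\theta$ is real. It is then a quadratic unit.

For $0\neq x\in\fg_1$, the components $x_\alpha$ and $x_\beta$ are Galois conjugate, hence both non-zero. Thus $z(x)=[x,\Ad(h)x]\neq0$. Let $V_x$ be the Heisenberg group with Lie algebra $\Q[h]x+\Q z(x)$. By the Serre relations, the $\mathfrak{sl}_2$-triples through $x_\alpha$ and $x_\beta$ generate $\mathfrak{sl}_3(\R)$. It follows that
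\begin{equation}\label{SU3}
\langle V_x,\ \exp\Q z(x)^{-1}\rangle\text{ has as Zariski closure a $\Q$-form of }SL_3(\R),
\end{equation}
up to isogeny, in which $V_x$ is the unipotent radical of a Borel subgroup.

Over $\Q$, the group $H$ is isogenous to $SO(J\oplus\langle e,f\rangle)$, with $J$ definite of dimension $k$. (For $k=2$, $J$ is the norm form of $K$.) Fix $0\neq x\in\fg_1$ with $\exp x\in\Gamma$, and write $z(x)=e\wedge z$ with $z\in J$. The stabiliser of $z$ in $H$ is a form of $SO(k,1)$ with Zariski dense integral points. Choose $\gamma\in\Gamma$ in it such that the vectors $\gamma^ie$ span $z^\perp$. Put
\[g=\gamma\exp x,\qquad p_i=\gamma^i\infty,\qquad z_i=\gamma^ie\wedge z .\]
The $z_i$, $i\in\Z$, generate $Lie(H)$. For distinct $i,j\in\{-1,0,1\}$, the elements $z_i$ and $z_j$ generate an $\mathfrak{sl}_2$, so that $z_j$ is a multiple of the inverse of $z_i$ relative to the pair $(p_i,p_j)$. This $\mathfrak{sl}_2$ acts on $\fs=\fg_1\oplus\fg_{-1}$ by a sum of standard representations.

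Let $\Delta=\langle g,h\rangle$. Let $N_i$ be the span of the vectors $y\in W(p_i)\cap\fs$ with $[y,\Ad(h)y]\in\Q z_i$. It is $h$-stable. Suppose that $y\neq0$ is such a vector and that $z_j\in W(p_j)$, with $j\neq i$. By (\ref{SU3}), transported by $H(\Q)$, and Theorem \ref{RV}, $\Delta$ contains an arithmetic subgroup of the group generated by $V_y$ and $\exp\Q z_j$. In particular,
\begin{equation}\label{transport}
z_j\in W(p_j)\quad\Longrightarrow\quad[z_j,N_i]\subset N_j .
\end{equation}

Lemma \ref{first} gives $x\in N_0$, and hence $z_0\in W$. As $\exp x$ normalises $W$, we have $W(p_1)=\gamma W$. So $N_1=\gamma N_0$ and $z_1\in W(p_1)$.

Consequently $\Delta\geq L(\Z)$, where $L$ is generated by $V_{\gamma x}$ and $\exp\Q z_0$. The group $\gamma^{-1}L\gamma$ is generated by $V_x$ and $\exp\Q z_{-1}$. It contains $\exp x$, so it equals $g^{-1}Lg$. Hence $z_{-1}\in W(p_{-1})$ as well.

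By (\ref{transport}) and symmetry, $\ad z_j:N_i\to N_j$ is bijective for distinct $i,j\in\{-1,0,1\}$. Also $\ad z_j$ kills $N_j$. So $\ad z_j$ maps $\fs'=N_{-1}+N_0+N_1$ into $N_j$. For $j=\pm1$, the operator $\ad z_0\ad z_j+\ad z_j\ad z_0$ is a non-zero scalar on $\fs$. Therefore
\[\fs'=N_{-1}+N_0=N_0+N_1 .\]
Moreover $\gamma N_{-1}=\gamma[z_{-1},N_0]=[z_0,N_1]=N_0$. Thus $\gamma\fs'=\fs'$, and $\fs'$ is stable under all the $\ad z_i$, hence under $Lie(H)$.

The space $\fs'\otimes\R$ contains $x_\alpha$ and $x_\beta$. As $A$ is a division algebra, $[\fg_2,[\fg_{-2},x_\alpha]]$ spans $\fg_\alpha$, and similarly for $\beta$. So $\fs'\supset\fg_1$ and $\fs'=\fs$. Then $N_0=[z_0,\fs]=\fg_1$, and $W=\fu$.

This completes the proof of Theorem \ref{main}.

\section{$S$-arithmetic groups}\label{Sar}

Suppose now that $S$ contains a finite place, and that $G$ is simply connected. We use the following well-known fact.

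\begin{lemma}\label{upgrade}
Let $\Delta\subset\Gamma$ satisfy $\Delta\geq G(O_K)$, and suppose that $\Delta$ is unbounded in $G(K_v)$ for each finite $v\in S$. Then $\Delta$ has finite index in $\Gamma$.
\end{lemma}

\begin{proof}
By strong approximation, the closure of $\Delta$ in the product of these groups $G(K_v)$ is open. Each projection of it is open and unbounded, hence surjective by a theorem of Tits \cite{P}. The intersection of the closure with each factor is then open and normal, so it is the whole factor. Thus $\Delta$ is dense in the product, and $\Gamma=\Delta\cdot(\Gamma\cap G(O_K))$.
\end{proof}

Let $F$, $R$ and $\theta$ be given by Lemma \ref{units} for $S$.

\medskip
{\it Case 1. $d[K:F]\leq2$.}

Take a generic $g\in\Gamma\cap G(O_K)$, and $h=\lambda(\theta)\in\Gamma$ after replacing $\theta$ by a power. Case 1 of Section \ref{higher} applies word for word, and gives $W\supset\fg_2$. The group $\Delta\cap Z$ is a module over $\Z[\theta^{\pm2}]$. By Lemma \ref{units}, it has finite index in $Z(O_S)$ up to commensurability.

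The proof of Proposition \ref{criterion}, with the $S$-arithmetic form of Theorem \ref{RV} for $H$, now gives $W=\fu$. The same module argument in $U/Z$ shows that $\Delta$ contains an $S$-arithmetic subgroup of $U$. If $G$ has $K$-rank one, we conclude by the $S$-arithmetic form of Theorem \ref{RV}. Otherwise Theorem \ref{RV} gives $\Delta\geq G(O_K)$, and Lemma \ref{upgrade} applies because $|\theta|_v>1$ at all finite $v\in S$.

\medskip
{\it Case 2. $d[K:F]>2$.}

Either $d\geq3$, or $d=2$ and $K$ is a CM field. So $H$ has real rank at least two. Choose $g=nv^{-1}$ and $h$ as in Case 2 or Case 3 of Section \ref{higher}, with the auxiliary primes away from $S$.

Fix $0\neq X\in\fg_2$, and put $g_t=g\exp(tX)$ with $t=N\theta^j$. For a suitable integer $N$ and all large $j$, the element $g_t$ lies in $\Gamma$, has the same $n$, and satisfies the conditions imposed on $g$ and $v$. The arguments of Section \ref{higher} do not require $g$ to be integral. Hence $\langle g_t,h\rangle\geq G(O_K)$.

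At each finite $v\in S$, the operator $t^{-2}\Ad(g_t)$ tends to $\frac12\Ad(g)(\ad X)^2$ as $j\to\infty$. This limit restricts to an automorphism of $\fg_{-2}$. So for large $j$, the operator $\Ad(g_t)$ has an eigenvalue of absolute value greater than $1$ at every such $v$. Lemma \ref{upgrade} applies, and Theorem \ref{mainS} is proved.

\begin{thebibliography}{BFML}

\bibitem[BT]{BT} A. Borel and J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, Invent. Math. {\bf 12} (1971).

\bibitem[BFML]{BFML} N. Brody, D. Fisher, M. Mj and W. van Limbeek, Greenberg--Shalom's commensurator hypothesis and applications, arXiv:2308.07785.

\bibitem[HM]{HM} R. Howe and C. C. Moore, Asymptotic properties of unitary representations, J. Funct. Anal. {\bf 32} (1979).

\bibitem[LR]{LR} D. D. Long and A. W. Reid, Small subgroups of $SL(3,\Z)$, Exp. Math. {\bf 20} (2011).

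\bibitem[Lu]{Lu} A. Lubotzky, Dimension function for discrete groups, in Proceedings of Groups -- St Andrews 1985, London Math. Soc. Lecture Note Ser. {\bf 121} (1986).

\bibitem[Ma]{Ma} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem[Me]{Me} C. Meiri, Generating pairs for finite index subgroups of $SL(n,\Z)$, J. Algebra {\bf 470} (2017); arXiv:1511.07798.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, Algebraic Groups and Number Theory, Academic Press, 1994.

\bibitem[P]{P} G. Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, Bull. Soc. Math. France {\bf 110} (1982).

\bibitem[PrR]{PrR} G. Prasad and A. Rapinchuk, Existence of irreducible $\R$-regular elements in Zariski-dense subgroups, Math. Res. Lett. {\bf 10} (2003).

\bibitem[R1]{R1} M. S. Raghunathan, Discrete Subgroups of Lie Groups, Springer, 1972.

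\bibitem[R2]{R2} M. S. Raghunathan, A note on generators for arithmetic subgroups of algebraic groups, Pacific J. Math. {\bf 152} (1992), 365--373.

\bibitem[Sa]{Sa} R. Sarma, $S$-arithmetic groups of $SL_2$ type, arXiv:math/0508198.

\bibitem[SV]{SV} R. Sharma and T. N. Venkataramana, Generations for arithmetic groups, Geom. Dedicata {\bf 114} (2005), 103--146; arXiv:math/0409345.

\bibitem[T1]{T1} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, C. R. Acad. Sci. Paris {\bf 283} (1976).

\bibitem[T2]{T2} J. Tits, Classification of algebraic semisimple groups, Proc. Sympos. Pure Math. {\bf 9} (1966).

\bibitem[Va]{Va} L. N. Vaserstein, The group $SL_2$ over Dedekind rings of arithmetic type, Mat. Sb. {\bf 89} (1972).

\bibitem[V1]{V1} T. N. Venkataramana, Zariski dense subgroups of arithmetic groups, J. Algebra {\bf 108} (1987).

\bibitem[V2]{V2} T. N. Venkataramana, On systems of generators of arithmetic subgroups of higher rank groups, Pacific J. Math. {\bf 166} (1994), 193--212.

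\bibitem[V3]{V3} T. N. Venkataramana, Unipotent generators for arithmetic groups, arXiv:2201.00306.

\end{thebibliography}

\end{document}
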